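# Equilibrium Shape of the Three-Dimensional Ising Crystal Near a Facet Edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves the Pokrovsky-Talapov law for the simple-cubic Kossel crystal (the 3D Ising model) at any fixed, sufficiently low temperature. No solid-on-solid or fermion approximation is made. For every azimuth, the surface free energy of a vicinal surface has a cubic term with coefficient $(\pi k_BT)^2/6\tilde\beta$, where $\tilde\beta$ is the step stiffness. Hence the edge of a $\{100\}$ facet is smooth, with exponents 3/2 in the normal direction and 3 in the tangential direction. The main tool is a transformation that peels a vicinal surface into single steps while preserving their order.

## 1. Introduction

The rounded part of an equilibrium crystal shape (ECS) is expected to fall away from a facet as the 3/2 power of the distance from the edge. The explanation goes back to Gruber and Mullins [1967] and Pokrovsky and Talapov [1979]. Steps are treated as noncrossing world lines of fermions, and the entropy they lose by avoiding one another gives a free energy cubic in the slope [Jayaprakash et al. 1983, 1984]. Einstein [2015] reviews this theory and its experimental tests, and concludes that the exponent is very robust.

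That derivation starts from a model of steps. In a lattice crystal at positive temperature, steps have overhangs and can merge or cross. They also interact through the islands and pits on the terraces and through bubbles in the bulk. Short-range forces cannot simply be discarded: they can bind a line to a wall [Ioffe et al. 2015] and can change the shape exponent [Akutsu 2011]. For the nearest-neighbor Kossel crystal, smooth edges were predicted by Rottman and Wortis [1984].

Rigorous results have been more limited. The Wulff construction is valid for the 3D Ising model [Bodineau 1999, Cerf and Pisztora 2000]. The term linear in the slope is given by the step free energy at low temperature [Miracle-Solé 1995, following Bricmont et al. 1986], but this does not decide whether the edge is sharp or smooth. The 3/2 law was known for solvable models, including the zero-temperature Ising corner [Cerf and Kenyon 2001, Ferrari and Spohn 2003].

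The closest recent result is that of Giuliani et al. [2026], who prove the law for weakly interacting dimers, at the border of a frozen facet with no thermal excitations. Laslier and Lubetzky [2026] obtain Gaussian fluctuations of tilted Ising interfaces, but they fix the slope before choosing the temperature, and so do not reach the facet edge. Chen et al. [2026] determine the fluctuation scale of solid-on-solid steps above a floor.

Here we obtain both the exponent and the amplitude for the full Ising model, whose facets fluctuate and which has no known solvable reference point at the edge. The proof uses the duplicated variables of Lebowitz [1974] and the cluster swapping of Sheffield [2005]. Caputo et al. [2014] used monotonicity to bound a solid-on-solid staircase by independent steps, which controls the linear term. The new element is a swapping rule that also retains the *positions* of the steps, so that the cost of their ordering can be computed.

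## 2. From Surface Free Energies to Trains of Steps

### 2.1 General Considerations

Each site $v=(x,y,z)\in\mathbb Z^3$ is occupied or empty, $\eta(v)=1$ or $0$. Each nearest-neighbor bond with unlike ends has weight $e^{-K}$; in Ising language $K=2J/k_BT$. We set $k_BT$ and the lattice spacing equal to 1.

Let $f(\mathbf p)$ be the surface free energy per projected area at slope $\mathbf p$ relative to (001), with $f_0=f(0)$. Let $\beta(\varphi)$ be the free energy per length of one step at azimuth $\varphi$, and let $\tilde\beta=\beta+\beta''$.

**Main result.** *There is a $K_0$ such that, for each $K\ge K_0$, $\beta$ is analytic, $\tilde\beta>0$, and*

$$
f(\mathbf p)=f_0+\beta(\varphi)\,|\mathbf p|+\frac{\pi^2}{6\tilde\beta(\varphi)}\,|\mathbf p|^3+o(|\mathbf p|^3)\tag{1}
$$

*as $\mathbf p\to0$, uniformly in the azimuth $\varphi$ of the steps.*

Sections 3–5 prove Eq. (1), and Section 6 deduces the ECS.

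### 2.2 More Formal Treatment

By symmetry it suffices to consider steps of mean direction $dx/dy=s=\tan\varphi$ with $|s|\le3/2$. Let $\rho$ be their density along $x$, so that $\mathbf p=\rho(1,-s)$. We call a fixed $y$ a *row*, a fixed $z$ a *layer*, and a fixed pair $(y,z)$ a *line*.

Take $k=L^4$ steps in the cylinder

$$
\Lambda=\{-L^2\le x\le k/\rho+L^2,\ \ 1\le y\le L,\ \ z\in\mathbb Z\}.
$$

Outside $\Lambda$, a site is occupied when $z\le b(x,y)$, where $b$ is $\lfloor\rho(x-sy)\rfloor$ truncated to $[0,k]$. Call the partition function $Z$. Truncating $b$ to $[j-1,j]$ leaves one step, in layer $j$, with partition function $Z_j$ and Gibbs measure $P_j$. Constant $b$ gives $Z_0$. Ratios of these quantities are defined by removing a cutoff in $z$.

Messager et al. [1992] showed that, with half-space boundary conditions, the interfacial free energy per area converges as the two sides of the base tend to infinity, and that $f$ is convex. Our truncation changes only $O(L^4)=o(kL)$ bonds. Hence

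$$
f(\mathbf p)-f_0=-\lim_{L\to\infty}\frac{\rho}{kL}\ln\frac{Z}{Z_0}.\tag{2}
$$

Throughout, $K$ is fixed, $L\to\infty$ first, and then $\rho\to0$; $o(\cdot)$ refers to this order of limits. All estimates are uniform in $s$. The symbols $\kappa$ and $\epsilon$ denote numbers that tend to $\infty$ and $0$, respectively, as $K\to\infty$. They may change from line to line, as may the positive constants $c,C$. Constants that must be beaten by $\kappa$ are purely combinatorial. We put $R=\lceil\rho^{-1/2}\rceil$.

## 3. Terraces and Single Steps

### 3.1 Walls and Defects

This subsection collects standard low-temperature results. Represent each broken bond by the closed unit plaquette that bisects it. The connected component that continues the exterior staircase is the interface $S$. The other components are *bulk contours*. Summing over them with the cluster expansion [Kotecký and Preiss 1986] gives $S$ a weight proportional to

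$$
\exp\Big(-K|S|-\sum_{\mathcal C\text{ touching }S}\Phi(\mathcal C)\Big),\qquad|\Phi(\mathcal C)|\le e^{-\kappa|\mathcal C|}.
$$

Here $\mathcal C$ is a connected union of $|\mathcal C|$ lattice cells (vertices, edges, plaquettes).

We make these terms positive by a device of Dobrushin et al. [1992]. Add $e^{-\kappa|\mathcal C|}$ to the exponent for each plaquette of $S$ and each $\mathcal C$ touching it, and compensate by raising $K$ by at most $\epsilon$. Each $\mathcal C$ then contributes a factor between $1$ and $1+e^{-\kappa|\mathcal C|}$. Expanding the product attaches to $S$ a random family of *decorations* with positive weights. (Sets protruding from $\Lambda$ are projected onto it. This changes only weights at its sides, and not the bounds.)

A *wall plaquette* is any plaquette of $S$ except a horizontal one that is alone in its column. Group the wall plaquettes and decorations into *polymers*, according to the connected components (*supports*) of their projection on the $x$-$y$ plane. The size of a polymer is its excess area plus the sizes of its decorations.

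By the decomposition of Dobrushin [1972], in the form of Holický et al. [1988], decorated interfaces correspond one-to-one to families of polymers with disjoint supports, each specified up to a vertical shift. The weights factorize. A polymer of size $t$ has weight at most $e^{-\kappa t}$ and lies in a connected set of at most $Ct$ cells.

Let $\Gamma$ be the family of *open* polymers, those joined to the exterior steps, with weight $w(\Gamma)$. The remaining, *closed* polymers form the same hard-core gas as on a flat surface, except that they avoid $\Gamma$. A second cluster expansion, over connected planar sets $\mathcal X$, gives

$$
\frac Z{Z_0}=\sum_\Gamma w(\Gamma)\exp\Big(-\sum_{\mathcal X\text{ meeting supp}\,\Gamma}\Phi'(\mathcal X)\Big),\qquad|\Phi'(\mathcal X)|\le e^{-\kappa|\mathcal X|}.\tag{3}
$$

The same formula holds for $Z_j/Z_0$. Weights are translation invariant for objects that do not touch the sides of $\Lambda$.

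Write $\eta^\circ$ for the configuration built from $\Gamma$ alone. We call closed polymers and bulk contours *defects*. A bulk contour *covers* the sites it encloses. A closed polymer covers the columns in, or surrounded by, its support. We need three facts.

(i) Given $\Gamma$, specified defects of total size $t$ are all present with probability at most $e^{-\kappa t}$. This is the Peierls bound.

(ii) A defect of size $t$ has horizontal extent at most $t$. At most $C^t$ such defects can cover a given site.

(iii) To obtain $\eta$ from $\eta^\circ$, insert the closed polymers from the outermost inward, and then the bulk contours. Inserting a defect of size $t$ changes at most $Ct^3$ sites, all covered by it.

We also use a counting bound. The number of ways to choose $r\le m$ points that lie in *some* connected set of $m$ cells through a given point is at most

$$
(Cm/r)^{3r}.\tag{4}
$$

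Indeed, when the points are listed along a tour of a spanning tree, their successive displacements form an integer vector with $3r$ components and $\ell^1$ norm at most $Cm$.

### 3.2 The Step as a Random Walk

For a single step, apply the positivity device again in Eq. (3), with the vertices of the support in place of plaquettes. The step acquires further decorations $\mathcal X$, which we include in its size and its weight $w$. We now make an Ornstein-Zernike decomposition (cf. Campanino et al. [2003]).

A row is a *cut* if its midplane meets exactly one wall plaquette of the step and no decoration. The cuts divide the step into an initial part, a sequence of *pieces* $\omega$, and a final part. (A step without cuts counts as an initial part.) The weight factorizes over these. A piece spans $\ell$ rows, has displacement $d$ along $x$, and has size $|\omega|$.

Each piece contains a self-avoiding path of vertical plaquettes, in the layer of the step, joining its two ends. Let $x_0,\dots,x_\ell$ be the positions at which this path first crosses successive rows. Put

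$$
N=\ell+\sum_i|x_i-x_{i-1}|,\qquad m=|\omega|-N.
$$

Then $w(\omega)\le e^{-KN-\kappa m}$. Moreover $m\ge\ell-1$, because no interior row is a cut.

Viewed as a word in the four lattice directions, the path arises from the directed path through the $x_i$ by inserting letters. The rest of the piece consists of clusters attached to the path. For given $x_i$ and $m$ there are therefore at most $\binom{N+m}{m}C^m$ pieces. Summing over $m$ at fixed $x_i$, with a smaller $\kappa$, gives

$$
\sum w(\omega)\,e^{\kappa m}\le e^{-(K-\epsilon)N}.\tag{5}
$$

For $|u|\le K-\frac12$ and $\tau\le K+1$ it follows that

$$
\sum_{\omega:\,m\ge1}w(\omega)e^{ud+\tau\ell+|\omega|/10}
\le\sum_{\ell\ge1}e^{-\kappa\max(1,\ell-1)}\Big[e^{1.2}\sum_{d}e^{-0.3|d|}\Big]^{\ell}\le\epsilon.\tag{6}
$$

The remaining, *bare* pieces have $\ell=1$ and weight $e^{-K'(1+|d|)}$, with $K\le K'\le K+\epsilon$. Their contribution to $\sum w\,e^{ud+\tau\ell}$ exceeds 1 at $\tau=K+1$. Thus there is a unique $\tau(u)$ for which

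$$
\Pi(\omega)=w(\omega)\,e^{ud+\tau(u)\ell}
$$

is a probability distribution. It satisfies $\langle e^{|\omega|/10}\rangle\le C$, and $\tau(u)$ is analytic by the implicit function theorem. Differentiating the normalization gives

$$
s=-\tau'(u)=\frac{\langle d\rangle}{\langle\ell\rangle},\qquad
D=-\tau''(u)=\frac{\langle(d-s\ell)^2\rangle}{\langle\ell\rangle}>0 .
$$

At $u=K-\frac12$ the slope tends to $(e^{1/2}-1)^{-1}>3/2$ as $K\to\infty$. So every $|s|\le3/2$ is attained. Fix the corresponding $u$, and set

$$
B(s)=\tau+us,\qquad\mu_j=e^{BL}\,(Z_j/Z_0)\,P_j .
$$

The tilts of all the parts of a step multiply to $e^{BL+O(1)}$. Up to a bounded factor, $\mu_j$ therefore weights a step by the product of $\Pi$ over its pieces, times the tilted weights of its two end parts. The counting in Eqs. (5) and (6) bounds the sum over end parts by $C$, even with a factor $e^{\mathrm{size}/10}$.

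Applied to a whole step, the same counting shows that steps of size at least $L^2/2$ have $\mu_j$-weight at most $e^{-cL^2}$, even with a factor $e^{\mathrm{size}/20}$. Only such steps can reach the $x$-sides of $\Lambda$, and they are negligible in all the sums below.

There are at most $L$ pieces, so $\mu_j$ has total mass at most $CL$. The mass is at least $e^{-o(L)}$ by the law of large numbers, with bare pieces correcting the endpoint in the last $o(L)$ rows. Thus $B$ is the step free energy per row. Since $B''=1/D$,

$$
\beta=B\cos\varphi,\qquad\tilde\beta=\frac1{D\cos^3\varphi}>0.\tag{7}
$$

Let $X_j(y)$ be the position of step $j$ at the last cut at or before row $y$; before the first cut it may be defined arbitrarily. Call the row *regular* for this step if it lies in a piece of size at most $R$. Let $I_j$ be the total size of the larger pieces and the end parts. The exponential tails give

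$$
\ln\int e^{I_j/20}\,d\mu_j\le CLe^{-cR}+O(\ln L).\tag{8}
$$

Finally, define

$$
\Delta=-\ln(Z/Z_0)-kLB,\qquad G=\pi^2D/6 .
$$

Since $\rho=|\mathbf p|\cos\varphi$, Eqs. (2) and (7) reduce Eq. (1) to

$$
\Delta=(G+o(1))\,\rho^2kL.\tag{9}
$$

## 4. Vicinal Surfaces: Upper Bound from Separated Steps

Fix $n$ and divide the steps into groups of $n$ consecutive ones. Here and below, the fewer than $n$ leftover steps contribute $O(L)$ and are ignored.

For the group following step $j$, use the coordinates $\xi_i=\rho(X_{j+i}-sy)-j$ and the time $\rho^2y$. We keep only configurations with bare end parts and pieces of size at most $R$. We also require $\xi$ to stay in a slightly shrunken copy of the simplex

$$
\tfrac12<\xi_1<\dots<\xi_n<n+\tfrac12 .
$$

The Dirichlet ground state of $-\frac D2\nabla^2$ in the full simplex is a Slater determinant of sines, with energy

$$
\frac{\pi^2D}{2n^2}\sum_{i=1}^ni^2=Gn\Big(1+\frac1n\Big)\Big(1+\frac1{2n}\Big).\tag{10}
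$$

Under independent $\Pi$-pieces, $\xi$ converges to Brownian motion with variance $D$ per unit time, by Donsker's theorem. The chance of a piece larger than $R$ during a scaled time $M$ is $O(nM\rho^{-2}e^{-cR})$, which tends to zero.

Require that $\xi$ return to a small ball about $(1,\dots,n)$ after each time $M$, and multiply the conditional probabilities, as in Mogulskii [1974]. For large $M$ and slight shrinking, the cost per unit scaled time is arbitrarily close to Eq. (10). Bare pieces in the last $O(1/\rho)$ rows bring the steps to their prescribed endpoints, at a cost independent of $L$.

The supports of these steps are at least $c/\rho$ apart, so together they form an admissible $\Gamma$ in Eq. (3). Its weight differs from the product of single-step weights only through sets $\mathcal X$ that meet two supports. Such sets change the logarithm by at most $CRkL\,e^{-c/\rho}=o(\rho^2kL)$. Since $n$ is arbitrary,

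$$
\Delta\le(G+o(1))\,\rho^2kL.\tag{11}
$$

In particular $Z/Z_0\ge e^{-CkL}$. Each open polymer is attached to a prescribed boundary point, so the terms of Eq. (3) with $|\Gamma|=t$ sum to at most $C^te^{-\kappa t}$. Hence

$$
|\Gamma|\le CkL\tag{12}
$$

holds in expectation, and with probability tending to 1 as $L\to\infty$.

## 5. Vicinal Surfaces: Lower Bound from Peeling

### 5.1 Peeling Off One Step at a Time

Sample the vicinal crystal $\eta$. Independently, sample flat crystals $\chi_1,\dots,\chi_{k-1}$, where $\chi_i$ has boundary height $i$. Start from $\eta_k=\eta$. For $j=k,\dots,2$, transform the pair $(\eta_j,\chi_{j-1})$ into a pair $(\eta_{j-1},\psi_j)$ as follows. Layers $z\ge j$ are called *upper* and the rest *lower*.

Consider the bonds with at least one end in $\Lambda$ such that the two crystals disagree at both ends, in the same sense. Open each independently with probability $1-e^{-2K}$. This divides the disagreement sites into clusters. Exchange the two crystals on a cluster if either

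- it contains an exterior site in an upper layer, or
- it contains no exterior site and more than half of its sites are upper.

The modified $\eta_j$ is called $\eta_{j-1}$, and the modified $\chi_{j-1}$ is called $\psi_j$. At the end put $\psi_1=\eta_1$.

At exterior disagreement sites, $\eta_j$ is occupied in the upper layers and empty in the lower ones. So no cluster contains exterior sites of both kinds. It follows that $\eta_{j-1}$ has boundary height $\min(b,j-1)$, and $\psi_j$ has the boundary condition of $Z_j$.

The exchange preserves the joint weight of the two crystals and the open bonds. A bond with both ends in disagreement has weight $1-e^{-2K}$ if open. If closed, it has weight $e^{-2K}$, whatever the senses at its ends. The weight of every other bond depends only on the sum of the two configurations.

The exchange is also one-to-one, because the rule depends only on the clusters, which are unchanged. So it maps the unnormalized product measure into a part of the new unnormalized product measure. Iterating, and removing the cutoff in $z$, we find that the law $Q$ of $(\psi_1,\dots,\psi_k)$ obeys

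$$
Q\le\frac{Z_1\cdots Z_k}{Z\,Z_0^{k-1}}\;P_1\otimes\dots\otimes P_k=e^{\Delta}\,\mu_1\otimes\dots\otimes\mu_k.\tag{13}
$$

This inequality persists when each $\psi_j$ is decorated according to its conditional law under $P_j$. By Jensen's inequality, any function $F$ of the $\psi_j$ then satisfies

$$
\langle F\rangle\le\Delta+\ln\int e^F\,d\mu_1\cdots d\mu_k.\tag{14}
$$

From here on, brackets denote averages over the whole construction. With Eqs. (8) and (11), this gives

$$
\Big\langle\sum_jI_j\Big\rangle\le C\rho^2kL.\tag{15}
$$

### 5.2 Errors Made in Peeling

We show that $\psi_j$ mostly agrees with $\eta$ in layer $j$. The majority rule lets us bound the errors by events involving the $\chi_i$ alone, which are independent of $\eta$.

Call a site *deviant* in $\chi_i$ if $\chi_i$ differs there from the perfect crystal $z\le i$. Let $d_i(v)=|z-i-\frac12|+\frac12$. Call $v$ *noisy* if, for some $i$, it belongs to a connected set of at least $d_i(v)$ sites, at least half of which are deviant in $\chi_i$. We claim that

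$$
\psi_j(v)=\eta(v)\quad\text{for every non-noisy }v\text{ in layer }j.\tag{16}
$$

Consider the exchange with $\chi_i$. The value $\eta_{i+1}(v)$ should pass to $\psi_{i+1}$ if $v$ is upper, and to $\eta_i$ if $v$ is lower. If it does not, the rule implies that the cluster of $v$ has, on the side opposite to $v$, either an exterior site or at least half of its sites.

Now $\chi_i$ is constant on the cluster, so all the sites on one of the two sides are deviant. If this is the side of $v$, a path in the cluster from $v$ toward the other side supplies at least $d_i(v)$ connected deviant sites. If it is the opposite side, the cluster has no exterior site there, since exterior sites are never deviant. The cluster is then at least half deviant, and it has more than $d_i(v)$ sites. In both cases $v$ is noisy. Following $v$ through the exchanges with $i\ge j-1$ proves Eq. (16).

Next we bound the noise, by an argument of the greedy-lattice-animal type [Cox et al. 1993]. Suppose that a connected set of $m$ sites through $v$ is at least half deviant. By fact (iii), there is a size $t$ for which at least $r=\lceil cm/t^5\rceil$ defects of size $t$ cover sites of the set. Otherwise there would be fewer than $\sum_tCt^3\cdot cm/t^5<m/2$ deviant sites, for a suitable absolute $c$.

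Call such a family of $r$ defects a *witness*. By Eq. (4) and fact (ii), the Peierls weights of all witnesses with given $i,m,t$ sum to at most

$$
\big[(Ct^5)^3C^te^{-\kappa t}\big]^r\le e^{-\kappa tr/2}.
$$

We have $tr\ge\max(t,cm/t^4)\ge\frac12[t+(cm)^{1/5}]$. Also, at most $2m$ values of $i$ have $d_i(v)\le m$. The total weight of the witnesses for $v$ is thus at most

$$
\sum_{m,t\ge1}2m\,e^{-\kappa[t+(cm)^{1/5}]/4}\le\epsilon<\tfrac14 .
$$

This series converges uniformly in $v$ and in the box. Witnesses with bounded $m$ and $t$ are disjoint when they belong to sites far apart in the same layer. Hence, for any fixed $a$, the probability that $a$ such sites are all noisy is at most $\epsilon^a+o(1)$ as their separations grow.

The fraction of noisy sites in a segment of $R$ sites along $x$ therefore has $a$th moment at most $\epsilon^a+o(1)$. Markov's inequality bounds the chance that this fraction reaches $1/4$ by $(4\epsilon)^a+o(1)$. Since $a$ is arbitrary,

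$$
\mathrm{Prob}(\text{at least }R/4\text{ sites of the segment are noisy})=o(1).\tag{17}
$$

### 5.3 The Peeled Steps Keep Their Order

Define the step positions in the original crystal by counting atoms:

$$
Y_j(y)=x_{\max}-\sum_{x=x_{\min}}^{x_{\max}}\eta^\circ(x,y,j),
$$

where $x_{\min}$ and $x_{\max}$ are the extreme coordinates in $\Lambda$. The positive part $(Y_j-Y_{j+1})_+$ is at most the number of occupied sites in the line $(y,j+1)$ that lie directly above empty ones. Each such overhang contributes to the size of $\Gamma$. Therefore

$$
\sum_{j,y}(Y_j-Y_{j+1})_+\le|\Gamma|,\qquad
\sum_{j,y}|Y_{j+1}-Y_j|\le(1+o(1))\frac{kL}\rho+2|\Gamma|.\tag{18}
$$

We now compare $Y_j$ with the position $X_j$ of the step in $\psi_j$. Along the line $(y,j)$, $\eta^\circ$ consists of runs of empty and occupied sites. The first run is empty and the last occupied, both being semi-infinite. Let $q(y,j)\ge1$ be the number of changes, so that $\sum q\le|\Gamma|$.

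At each finite end of each run of at least $R$ sites, call the nearest $R$ sites of the run a *test*. There are at most $2|\Gamma|$ tests, all determined by $\Gamma$. A test *fails* if one of the three equalities

$$
\eta^\circ=\eta,\qquad\eta=\psi_j,\qquad\psi_j=\psi_j^\circ
$$

is violated at $R/4$ or more of its sites. We show that on average only $o(kL)$ lines contain a failed test.

For the first and third equalities we use the following estimate. Fix $\nu$ segments of length $R$, in independent crystals. Suppose that those in the same crystal lie in one layer and in rows at least $R$ apart. A defect of size $t$ covers at most $\min(t,R)(1+t/R)\le2t$ of their sites. To cover a quarter of every segment, the defects meeting the segments must have total size at least $\nu R/8$. By facts (i) and (ii), this has probability at most

$$
e^{-\kappa\nu R/16}\exp\Big(\nu R\sum_tC^te^{-\kappa t/2}\Big)\le e^{-\nu R}.\tag{19}
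$$

*First equality.* Condition on $\Gamma$ and apply Eq. (19) with $\nu=1$. By Eq. (12), the mean number of failures is $o(kL)$.

*Second equality.* The tests are independent of the $\chi_i$. Equations (12), (16) and (17) again give a mean of $o(kL)$.

*Third equality.* Here the tests are correlated with the $\psi_j$, so we sum over their possible locations. Let $\nu=\lceil\rho kL\rceil$. If at least $R\nu$ lines have such a failure, we can select $\nu$ failed tests in distinct lines whose rows are congruent modulo $R$.

Each test adjoins a plaquette of $\Gamma$. With probability tending to 1, $\Gamma$ and the boundary staircase at $y=0$ lie in one connected set of at most $CkL$ cells. By Eq. (4), there are then at most $(C/\rho)^{3\nu}$ possible selections. Equations (11), (13) and (19) bound the probability that some selection fails entirely by

$$
e^{C\rho^2kL}\,(CL)^k\,(C/\rho)^{3\nu}\,e^{-\nu R}.
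$$

For small $\rho$ this tends to zero as $L\to\infty$. Since $R\nu=o(kL)$, the third case is settled.

Call the line $(y,j)$ *good* if none of its tests fails and $y$ is regular for $\psi_j$. By the above and Eq. (15), the mean number of other lines is $o(kL)$.

On a good line, $\psi_j^\circ$ is empty for $x<X_j-R$ and occupied for $x>X_j+R$. Each test contains a site where $\eta^\circ=\psi_j^\circ$. Thus every empty run of at least $R$ sites ends by $X_j+2R$, and every such occupied run begins after $X_j-2R$. The shorter runs contain at most $qR$ sites in all. Consequently

$$
|X_j(y)-Y_j(y)|\le CR\,q(y,j)\quad\text{on good lines}.\tag{20}
$$

### 5.4 The Cost of Order

Divide the steps again into groups of $n$. For a large constant $A$, define a potential on $\mathbb R^n$,

$$
V(\xi)=G\min\Big\{A,\ \ 2|\xi_n-\xi_1|+A\sum_{i<n}(\xi_i-\xi_{i+1})_+\Big\}.
$$

The first term in the sum acts as a pressure on the group, and the second penalizes wrong ordering. Evaluate $V$ at $\rho X(y)$, where $X$ is the vector of positions in a group.

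Since $V$ is bounded, lines that are not good contribute $o(kL)$. Since $V$ is Lipschitz, Eq. (20) lets us replace $X$ by $Y$ on the rest, with a mean error $O(\rho R\,kL)=o(kL)$. Equations (12) and (18) then give

$$
\Big\langle\sum_{\text{groups}}\sum_yV(\rho X(y))\Big\rangle\le(2G+o(1))\,kL.\tag{21}
$$

Let $E_A$ be the bottom of the spectrum of $-\frac D2\nabla^2+V$. As $A\to\infty$, $E_A$ increases to the Dirichlet ground-state energy in the chamber $\xi_1<\dots<\xi_n$, with potential $2G(\xi_n-\xi_1)$. To see this, remove the center of mass. Near-minimizers are then tight and bounded in $H^1$, and their limit points vanish outside the chamber.

In the limiting problem, drop the kinetic energies of the two outer particles. The other $n-2$ are free fermions in an interval of some length $h$, with energy at least $G(n-2)^3/h^2$, as in Eq. (10). Hence

$$
\lim_{A\to\infty}E_A\ge\min_{h>0}\Big[\frac{G(n-2)^3}{h^2}+2Gh\Big]=3G(n-2).\tag{22}
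$$

For bounded potentials, the Feynman-Kac semigroup has the same exponential decay rate on $L^\infty$ as on $L^2$ [Simon 1982]. Given $\delta>0$, we can therefore choose $M$ so that Brownian motion from any starting point satisfies

$$
\mathbb E\exp\Big(-\int_0^MV\,dt\Big)\le e^{-M(E_A-\delta/2)}.\tag{23}
$$

Divide the rows into blocks of $\lfloor M/\rho^2\rfloor$. Call a block *usable* for a group if its first row is regular for all $n$ steps and it ends before any of their final parts begins. For each group put

$$
F=\sum_{\text{usable blocks}}\Big[M(E_A-\delta)-\rho^2\sum_{y\in\text{block}}V(\rho X(y))\Big].
$$

Suppose first that the steps continue forever as independent sequences of $\Pi$-pieces. Condition on all the pieces begun by the first row of a block. If that row is regular, the unfinished pieces have size at most $R=o(1/\rho)$, so Donsker's theorem applies uniformly in the conditioning. The convergence is uniform in the starting positions because $V$ is bounded and Lipschitz. The common drift cancels in $V$.

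By Eq. (23), for small $\rho$ the exponential of the block's term has conditional mean at most 1. The exponentials of the partial sums of $F$ thus form a supermartingale.

For the actual steps we must also sum over the end parts, the number of pieces in each step, and the number of blocks completed before the first final part. This gives

$$
\int e^F\prod_{j\in\text{group}}d\mu_j\le(CL)^{n+1}.\tag{24}
$$

Almost all blocks are usable. A piece of size $t>R$ contains the first rows of at most $2t/R$ blocks, and an end part of size $t$ spoils at most $2+2t/R$ blocks. By Eq. (15), the mean number of unusable blocks, summed over groups, is $O(\rho^2kL/R)+O(k)=o(\rho^2kL)$.

Now insert the sum of $F$ over all groups into Eq. (14). Equations (21) and (24) yield

$$
\Delta\ge\Big[\frac{E_A-\delta}{n}-2G-o(1)\Big]\rho^2kL .
$$

After the limits in $L$ and $\rho$, let $\delta\to0$, then $A\to\infty$, then $n\to\infty$. By Eq. (22), the lower limit of the bracket is at least $G$. Together with Eq. (11), this proves Eq. (9) and hence Eq. (1).

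The ranges $|s|\le3/2$ about the two axes overlap and cover all azimuths. On the overlap both expressions for $\beta$ equal the directional derivative of $f$ at the origin. So $\beta$ is analytic on the whole circle.

## 6. Critical Behavior at the Facet Edge

With the Lagrange multiplier for the volume set to 1, the Wulff construction gives the top of the crystal as

$$
z(\mathbf r)=\min_{\mathbf p}\,[f(\mathbf p)+\mathbf p\cdot\mathbf r].
$$

The facet, at height $f_0$, is the 2D Wulff shape of $\beta$. Its edge is analytic, with radius of curvature $\tilde\beta$.

Take $\mathbf r$ a small distance $t$ outside the edge, and write $g=\pi^2/6\tilde\beta$ for the nearest edge point. The function $f-f_0-\beta|\mathbf p|$ is convex along rays and, by Eq. (1), positive near the origin. So every minimizing $\mathbf p$ tends to zero with $t$. Since $\tilde\beta>0$, the direction of $-\mathbf p$ tends to the outward normal. Therefore

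$$
f_0-z=\max_{p\ge0}\,[\,tp-(g+o(1))p^3\,],
$$

where only small $p$ compete, and

$$
f_0-z=\frac{2\sqrt{2\tilde\beta}}{3\pi}\;t^{3/2}\,(1+o(1)),\qquad
|\mathbf p|^2=\frac{2\tilde\beta\,t}{\pi^2}\,(1+o(1)).\tag{25}
$$

The slope is thus continuous at every point of the facet edge, and the shape exponent is $\vartheta=3/2$.

A displacement $y$ along the tangent to the edge corresponds to $t\sim y^2/2\tilde\beta$. Equation (25) then gives

$$
f_0-z\sim\frac{|y|^3}{3\pi\tilde\beta}.\tag{26}
$$

This establishes for the Ising crystal the tangential exponent $\vartheta_y=3$ found in solvable and fermion models by Dahmen et al. [1998] and Akutsu et al. [1998].

Finally, consider a collar of width $t$ outside an arc of the edge. Its area is asymptotic to $t\int\tilde\beta\,d\varphi$. By Eq. (25), the slopes of its supporting planes fill a sector of area asymptotic to

$$
\frac12\int|\mathbf p|^2d\varphi\sim\frac t{\pi^2}\int\tilde\beta\,d\varphi .
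$$

The Gaussian curvature averaged over the collar therefore tends to $1/\pi^2$, independently of azimuth and of $K$. This is the universal jump predicted by Akutsu et al. [1988], here in averaged form.

## 7. Conclusions

At low temperature the free-fermion coefficient of the cubic term is exact for the nearest-neighbor Kossel crystal. Overhangs, step contacts, terrace excitations and bulk bubbles enter to this order only through $f_0$ and $\beta(\varphi)$. They do not produce a sharp facet edge or a quadratic term in the free energy.

The result has limits. It does not extend up to the roughening temperature, and it gives no rate for the remainder in Eq. (1), so it does not establish a quartic term. It does not show that $f$ is differentiable at nonzero slope, which is why the curvature is averaged. Elastic $\ell^{-2}$ repulsions, which are expected to change the amplitude, are absent from the model. The peeling inequality (13) itself holds at every temperature; low temperature was needed only to control single steps and the defects on flat terraces.
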